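\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{On the Barbot Components of a Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\R{\mathbf{R}}
\def\H{\mathbf{H}}
\def\P{\mathbf{P}}
\def\cB{\mathcal{B}}
\def\cW{\mathcal{W}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\def\DF{\mathcal{DF}}
\def\tr{\mathrm{tr}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a free group of rank at least $2$. We prove that an Anosov representation $\Gamma\to SL_3(\R)$ can be deformed, through Anosov representations, to a Schottky group in $SL_2^{\pm}(\R)$ if and only if all its triples of limit flags have negative triple ratio. We list the resulting components, the Barbot components, and show that each has the homotopy type of a lens space. Each one is also a whole connected component of the interior of the set of discrete faithful representations, and its boundary is a Lipschitz hypersurface at every Zariski dense point.
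\end{abstract}

\section{Introduction}

Let $\Gamma$ be a free group of finite rank $k\geq 2$, let $G=SL_3(\R)$, and let $\cR={\rm Hom}(\Gamma,G)\cong G^k$. Let $\DF\subset\cR$ be the set of discrete faithful representations. The Anosov representations [{\bf Lab}], [{\bf GW}] form an open subset of $\cR$ contained in $\DF$. In this paper we describe the {\it Barbot components\/} of this open set, for every surface with fundamental group $\Gamma$.

A Fuchsian group can act on the projective plane so as to preserve either a conic or a line. Deforming the first action gives the positive representations, which have the global coordinates of Fock and Goncharov [{\bf FG}]. Deformations of the second action were first studied by Barbot [{\bf Bar}]. They can stop being Anosov, and the problem of finding the shape and the components of the Anosov set goes back to his paper.

There are complete answers for two kinds of groups with very few parameters. Lee, Lee, and Stecker [{\bf LLS}] treat triangle reflection groups, where the moduli space has dimension at most $1$. Schwartz [{\bf S2}], building on [{\bf S0}] and on Barbot, Lee, and Val\'erio [{\bf BLV}], treats the modular group, where it has dimension $3$. He finds a component of discrete faithful representations which is a half-space, with Anosov interior and with the Pappus groups as boundary. For larger groups, special families have been studied: reducible representations [{\bf Lah}], [{\bf BF}], and a slice given by Higgs bundles [{\bf BD}]. Our moduli spaces have dimension $8k-8$.

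Call $\sigma:\Gamma\to SL_2^{\pm}(\R)$ {\it Schottky\/} if it defines a faithful convex cocompact action on $\H^2$. The quotient is a surface with funnels, orientable or not. The representation $\widehat\sigma=\sigma\oplus\det\sigma$ is Anosov. For $\gamma\neq1$ let $\epsilon(\gamma)$ be the sign of the eigenvalue of $\sigma(\gamma)$ of largest modulus. Writing $r$ for the spectral radius, we define the closed set
$$\cW=\{\rho\in\cR:\ \epsilon(\gamma)\,r(\rho(\gamma))\mbox{ is an eigenvalue of }\rho(\gamma)\mbox{ for all }\gamma\neq1\}.$$
Let $\cB=\cB(\sigma)$ be the set of Anosov representations in $\cW$.

\begin{theorem}\label{one}
Let $\sigma$ be any Schottky representation.
\begin{enumerate}
\item $\cB$ is connected, and is a component of the set of Anosov representations. It deformation retracts onto the $SO(3)$-conjugacy class of $\widehat\sigma$, which is the lens space $L(4,1)$.
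\item $\cB$ is the interior of $\cW$. It is a connected component of the interior of $\DF$, and even of the interior of the set of faithful representations.
\item Near any Zariski dense point of $\partial\cB$ there are smooth coordinates in which $\cB$ is the region above the graph of a Lipschitz function.
\end{enumerate}
\end{theorem}

The Barbot components can also be recognized without mentioning a surface. Call an Anosov representation {\it negative\/} if every triple of distinct limit flags has negative triple ratio.

\begin{theorem}\label{two}
An Anosov representation lies in some $\cB(\sigma)$ if and only if it is negative. Two components $\cB(\sigma)$ and $\cB(\sigma')$ coincide if and only if $\sigma'$ can be deformed through Schottky representations to a conjugate of $\sigma$.
\end{theorem}

Thus the negative Anosov representations have exactly $2^k$ components for each marked surface, one for each lift to $SL_2^{\pm}(\R)$.

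Statement 2 is an analogue of Sullivan's stability theorem for Kleinian groups [{\bf Su}]. Potrie [{\bf P}] and Kassel [{\bf K}] asked whether that theorem survives in higher rank. For free groups in $SL_3(\R)$, Carvajales, Lessa, and Potrie [{\bf CLP}] prove a version for reducible representations, while for virtually free groups there are counterexamples in $GL_3(\R)$ [{\bf Ts}]. In contrast to the modular group, here one has to pass to the interior of $\DF$: twisting $\widehat\sigma$ by large characters leads out of $\overline{\cB}$ without leaving $\DF$ [{\bf Lah}]. We do not settle the stability question away from the Barbot components, nor the connectedness question for closed surfaces.

Our main tool is a projective version of Thurston's strip deformation [{\bf Th}], [{\bf DGK}]. Infinitesimal strips were used for positive representations in [{\bf BZ}], and the box morphing of [{\bf BLV}] and the shears of [{\bf S1}] are relatives. The key point is that the conditions defining $\cW$ force points and lines in the limit set to pair with the same signs as vectors in $\R^2$. Inserting a strip only adds terms with these signs. So a strip of any positive width gives an Anosov representation, and a wide strip reduces everything to a finite configuration of flags. The proofs use no computer calculation.

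This paper is organized as follows.
\begin{itemize}
\item In \S 2 we collect background material.
\item In \S 3 we place flags in the gaps of the limit set.
\item In \S 4 we insert strips and prove Statement 1.
\item In \S 5 we prove Theorem \ref{two}.
\item In \S 6 and \S 7 we prove Statements 2 and 3.
\end{itemize}

\section{Geometric Preliminaries}

\subsection{Flags and Matrices}

Let $V=\R^3$. An {\it oriented flag\/} is a pair $f=(v,\phi)$ of nonzero elements of $V$ and $V^*$ with $\phi(v)=0$, each taken up to a positive multiple. We write $-f=(-v,-\phi)$. The group $SO(3)$ acts simply transitively on oriented flags, so the space $L$ of pairs $\pm f$ is the lens space $L(4,1)$. Two flags are {\it transverse\/} if $\phi_1(v_2)\phi_2(v_1)\neq0$. The {\it triple ratio\/} of three pairwise transverse flags is
$$\frac{\phi_1(v_2)\phi_2(v_3)\phi_3(v_1)}{\phi_2(v_1)\phi_3(v_2)\phi_1(v_3)}.$$
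It equals $-1$ when the three points are collinear.

A matrix $g$ is {\it proximal\/} if it has a simple eigenvalue $\lambda$, the {\it dominant\/} one, of larger modulus than the others. Then $p(g)=\lim g^n/\lambda^n$ is a rank one projection. We call $g\in G$ {\it loxodromic\/} if $g$ and $g^{-1}$ are proximal. We often use the following observation. If positive multiples of $g_n$ converge to a rank one matrix of trace $t\neq0$, then for large $n$ the matrix $g_n$ is proximal and its dominant eigenvalue has the sign of $t$.

A {\it proper cone\/} is a closed convex cone which has nonempty interior and contains no line. By the Perron--Frobenius theorem, a matrix preserving a proper cone has its spectral radius as an eigenvalue.

\subsection{Schottky Groups}\label{schottky}

We fix $\sigma$, and abbreviate $\sigma(\gamma)x$, $\det\sigma(\gamma)$, $p(\sigma(\gamma))$ to $\gamma x$, $\det\gamma$, $p(\gamma)$. We also write $p_\rho(\gamma)=p(\rho(\gamma))$. For $x,y\in\R^2$ let $\la x,y\ra=\det(x,y)$.

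The limit set of $\sigma$ is a Cantor set in $\R\P^1$. The components of its complement are the {\it gaps\/}. They have disjoint closures and form finitely many orbits. The stabilizer of a gap is infinite cyclic, has determinant $1$, and fixes both endpoints. We call its two generators {\it peripheral\/}.

A nontrivial normal subgroup of $\Gamma$ has no finite orbit in $\R\P^1$. Looking at the boundary of a convex hull, we get the {\it half-plane property\/}: the orbit of a nonzero vector under such a subgroup lies in no closed half-plane.

Cut $\H^2/\Gamma$ into a disk along $k$ geodesics which run from funnel to funnel and are disjoint, even at infinity. We call this a {\it cut system\/}. It gives a basis of $\Gamma$, whose members and their inverses we call {\it letters\/}, and disjoint closed intervals $I_a\subset\R\P^1$, one per letter, with
$$a(\R\P^1-{\rm int}\,I_{a^{-1}})=I_a.$$
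The two endpoints of $I_a$ lie in two different gaps.

Choose a convex cone $J_a\subset\R^2$ over $I_a$, spanned by vectors $y_a,z_a$ with $\la y_a,z_a\ra>0$. The cone $J_a^*=\{x:\la x,J_a\ra\geq0\}$ is spanned by $y_a,-z_a$, and $aJ_{a^{-1}}=\pm J_a^*$. For $b\neq a^{-1}$ let $e(a,b)$ be the sign with $e(a,b)\,aJ_b\subset J_a$. For a cyclically reduced word we have
\begin{equation}\label{signs}
\epsilon(a_1\cdots a_n)=e(a_1,a_2)e(a_2,a_3)\cdots e(a_n,a_1).
\end{equation}

\subsection{Anosov Representations}

Order eigenvalues so that $|\lambda_1|\geq|\lambda_2|\geq|\lambda_3|$. By [{\bf KP}], a representation $\rho$ is Anosov if and only if there is some $\kappa>0$ such that
\begin{equation}\label{gap}
\log|\lambda_1/\lambda_2|(\rho(\gamma))\geq\kappa n
\end{equation}
for all cyclically reduced words $\gamma$ of length $n$. The property is open, and can be checked on a finite index subgroup. Such a $\rho$ is discrete and faithful, and it has an equivariant limit map from $\partial\Gamma$ to the flag variety. This map is continuous, varies continuously with $\rho$, sends distinct points to transverse flags, and sends attracting fixed points to attracting flags [{\bf GW}].

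The signs of dominant eigenvalues are locally constant among Anosov representations. Hence $\cB$ is a union of components of the Anosov set.
\newline\newline
{\bf The Cone Criterion:\/} Suppose there are proper cones $D_a\subset V$ with
$$e(a,b)\rho(a)(D_b-\{0\})\subset{\rm int}\,D_a\qquad\mbox{whenever }b\neq a^{-1}.$$
Then $\rho$ is Anosov, by the multicone criterion in [{\bf BPS}, \S 5]. Equation \ref{signs} and Perron--Frobenius then give $\rho\in\cB$.

\subsection{Generic Representations}\label{generic}

We use the following standard facts.
\begin{itemize}
\item For $\gamma\neq1$ the map $\rho\mapsto\rho(\gamma)$ is a submersion on a dense open subset of $\cR$. This is Borel's theorem [{\bf Bor}].
\item A faithful irreducible $\rho$ is {\it strongly irreducible\/}: every finite index subgroup acts irreducibly. (Otherwise a finite index normal subgroup would be diagonal.)
\item A faithful $\rho$ is Zariski dense unless it is reducible or preserves a nondegenerate quadratic form. The representations of these two kinds form a closed semialgebraic set of codimension at least $2$. Let $\cR^*$ be its complement.
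\item A Zariski dense subgroup of $G$ is discrete or dense, and $\DF$ is closed [{\bf GM}].
\end{itemize}

\section{Flags in the Gaps}

\subsection{Frames}

Call $\rho\in\cW$ {\it admissible\/} if it maps peripheral elements to loxodromic ones, and is either Anosov, or faithful and irreducible. Every member of $\cB$ is admissible.

Let $Y\subset\R^2-\{0\}$ be the set of vectors $x$ such that $[x]$ lies in the closure of a gap. A {\it frame\/} assigns an oriented flag $f_x=(v_x,\phi_x)$ to each ray in $Y$, with $f_{-x}=-f_x$, subject to three conditions.
\begin{enumerate}
\item[(F1)] $\rho(\gamma)v_x=v_{\gamma x}$ and $\phi_x\circ\rho(\gamma)^{-1}=(\det\gamma)\phi_{\gamma x}$, up to positive multiples.
\item[(F2)] $\phi_x(v_y)\la x,y\ra\geq0$. The inequality is strict when $[x]$ and $[y]$ are distinct and each lies in an open gap.
\item[(F3)] Over the attracting fixed point of a peripheral element $c$, the flag is the attracting flag of $\rho(c)$. If the positive combinations of $x_-,x_+$ sweep out a gap, and $x$ is one of them, then $v_x$ is a positive combination of $v_{x_\pm}$ and $\phi_x$ is a positive combination of $\phi_{x_\pm}$.
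\end{enumerate}

\begin{lemma}\label{frame}
Each admissible $\rho$ has a frame. Up to a global sign, the frame can be chosen to depend continuously and $SO(3)$-equivariantly on $\rho$.
\end{lemma}

\startproof
We first treat the endpoints of the gaps. For each peripheral $c$ write
$$p(c)=x_c^+\otimes\la x_c^-,\cdot\ra,\qquad p_\rho(c)=v_c\otimes\phi_c.$$
Applying the definition of $\cW$ to $c_1^{2n}\cdots c_j^{2n}\gamma$, with $n$ large, gives
\begin{equation}\label{cycle}
\tr\big(p_\rho(c_1)\cdots p_\rho(c_j)\rho(\gamma)\big)\ \tr\big(p(c_1)\cdots p(c_j)\sigma(\gamma)\big)\geq0.
\end{equation}
Draw an arrow $c\to d$ when $\phi_c(v_d)\neq0$, and label it with the sign of $\phi_c(v_d)\la x_c^-,x_d^+\ra$. This sign is nonzero, because $\la x_c^-,x_d^+\ra=0$ only when $d=c^{-1}$, and then there is no arrow. By Equation \ref{cycle} with $\gamma=1$, the product of the labels around any directed cycle is positive.

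There is a directed path from any $c$ to any $d$. When $\rho$ is Anosov this follows from transversality. Otherwise, strong irreducibility gives some $\gamma$ with $\phi_c(\rho(\gamma)v_c)\,\phi_c(\rho(\gamma)^{-1}v_d)\neq0$, and then $c\to\gamma c\gamma^{-1}\to d$.

So, we can change the signs of the pairs $(v_c,\phi_c)$ to make all labels positive, and we can do this uniquely up to a global sign. Assign $v_c$ to $x_c^+$ and $\phi_c$ to $x_c^-$. Up to a global sign, this is the only way to orient the attracting flags so that (F2) holds at the endpoints of the gaps. The uniqueness implies continuity in $\rho$.

The uniqueness also implies that (F1) holds up to a sign $\chi(\gamma)$, and $\chi$ is a homomorphism. Equation \ref{cycle} with $j=1$ gives $\chi(\gamma)=1$ whenever $\phi_c(\rho(\gamma)v_c)\neq0$. This happens for all $\gamma$ when $\rho$ is Anosov, and for some $\gamma$ in each coset of $\ker\chi$ when $\rho$ is strongly irreducible. Hence $\chi=1$.

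Now take one gap from each orbit. For one generator $c$ of its stabilizer, the gap is swept out by $x(t)=x_c^-+tx_c^+$ with $t>0$. Scale the flags $(v_\pm,\phi_\pm)$ at $x_c^\pm$ so that $|v_\pm|=1$ and $\phi_-(v_+)=1=-\phi_+(v_-)$. Define
$$f_{x(t)}=(v_-+t^\kappa v_+,\ \phi_-+t^\kappa\phi_+),$$
where $\kappa>0$ is chosen so that $(\lambda_1/\lambda_3)(\rho(c))$ is the $\kappa$th power of the ratio of the eigenvalues of $\sigma(c)$. Both $\lambda_1$ and $\lambda_3$ have the sign $\epsilon(c)$, so (F1) holds for $c$. We use (F1) to extend to all gaps.

It remains to check strictness in (F2). Within a gap we have $\phi_{x(s)}(v_{x(t)})=t^\kappa-s^\kappa$. For different gaps, $\phi_x(v_y)$ is a positive combination of four numbers $\phi_{x_\pm}(v_{y_\pm})$, each of which is zero or has the sign of $\la x,y\ra$. They are not all zero, because two independent covectors cannot both kill a plane.
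\endproof

\subsection{The Cones}

Let $\rho$ be admissible. Let $C_a\subset V$ be the closed convex cone generated by the $v_x$ with $x\in Y\cap J_a$. Let $C_a^*\subset V^*$ be the one generated by the $\phi_x$ with $x\in Y\cap J_a^*$. By (F2), the members of $C_a^*$ are nonnegative on $C_a$. Define
$$u_a=v_{y_a}+v_{z_a}\in C_a,\qquad\psi_a=\phi_{y_a}-\phi_{z_a}\in C_a^*.$$

\begin{lemma}\label{strict}
We have $\psi_a(u)>0$ for all nonzero $u\in C_a$, and $\psi(u_a)>0$ for all nonzero $\psi\in C_a^*$.
\end{lemma}

\startproof
We prove the first statement. The second has the same proof, with $v$ and $\phi$ exchanged. It suffices to bound $\psi_a(v_x)/|v_x|$ away from $0$ on $Y\cap J_a$. If there is no such bound, we find unit vectors $x_n\to x$ and $v_{x_n}\to u$ with $\phi_{y_a}(u)=\phi_{z_a}(u)=0$.

One of $[y_a],[z_a]$ lies in a gap $\Omega$ whose closure misses $[x]$. Let $\Omega$ be swept out by the positive combinations of $x_\pm$. The numbers $\la x_\pm,x\ra$ are nonzero and have the same sign. So (F2) and (F3) give $\phi_{x_\pm}(u)=0$.

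Suppose $\rho$ is Anosov. For large $n$, the closed gaps containing $[x_n]$ lie in a compact arc disjoint from $\overline\Omega$. By transversality there is a uniform bound $|\phi_{x_+}(v)|\geq\delta|v|$ at the endpoints of these gaps, and the sign is the same at both ends of each gap. By (F3) the bound holds for $v_{x_n}$, a contradiction.

Suppose $\rho$ is irreducible. Let $c$ generate the stabilizer of $\Omega$. Then $u$ is the middle eigenvector of $\rho(c)$. Hence the closed cone
$$\{x'\in\R^2:\ \phi_y(u)\la y,x'\ra\geq0\mbox{ for all }y\in Y\}$$
is invariant under $c^{\pm2}$. It contains $x=\alpha x_-+\beta x_+$, where $\alpha\beta<0$, and so it contains $\alpha x_-$ and $\beta x_+$. When $[y]\notin\overline\Omega$ the numbers $\la y,x_\pm\ra$ are nonzero and have the same sign, and so $\phi_y(u)=0$. This also holds when $[y]\in\overline\Omega$. So the $\phi_y$ span a proper invariant subspace, a contradiction.
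\endproof

\section{Strip Deformations}

\subsection{Basic Definitions}

A {\it marking\/} of a representation $\rho\in\cR$ is an assignment of oriented flags $f_x=-f_{-x}$ to the rays over the $4k$ endpoints of the intervals $I_a$. We require the strict form of (F2), and we require (F1) when $\gamma=a$ is a letter and $[x]\in\partial I_{a^{-1}}$. Let $\cM$ be the space of marked representations, with markings taken up to a global sign. An admissible representation is marked by its frame.

For each endpoint let $N_x=v_x\otimes\phi_x$. We scale these matrices to have norm $1$ on $\partial I_a$ when $a$ is in the basis, and so that $\rho(a)N_x\rho(a)^{-1}=(\det a)N_{ax}$ on $\partial I_{a^{-1}}$. Define
\begin{equation}
X_a=N_{y_a}-N_{z_a},\qquad\rho_s(a)=\exp(sX_a)\rho(a).
\end{equation}
The letter $a$ carries $([y_{a^{-1}}],[z_{a^{-1}}])$ to $([z_a],[y_a])$ if $\det a=1$, and to $([y_a],[z_a])$ if $\det a=-1$. In both cases $\rho(a)X_{a^{-1}}\rho(a)^{-1}=-X_a$. Hence $\rho_s(a^{-1})=\rho_s(a)^{-1}$, and $\rho_s\in\cR$. We think of $\rho_s$ as the result of inserting a strip of width $s$ along each cut.

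\subsection{Strips of Any Width}

\begin{lemma}\label{strip}
If $\rho$ is admissible then $\rho_s\in\cB$ for all $s>0$.
\end{lemma}

\startproof
Call a linear map $Q$ {\it positive from $b$ to $a$\/} if $QC_b\subset C_a$ and $C_a^*\circ Q\subset C_b^*$. Sums and compositions of positive maps are positive. For $b\neq a^{-1}$, the map $T=e(a,b)\rho(a)$ is positive from $b$ to $a$, by (F1). Dropping the subscript $a$ from $y$ and $z$, we have
$$X_a=v_y\otimes\phi_y+v_z\otimes(-\phi_z),\qquad X_a^2=m_1\,v_y\otimes(-\phi_z)+m_2\,v_z\otimes\phi_y,$$
where $m_1=\phi_y(v_z)>0$ and $m_2=-\phi_z(v_y)>0$. The four tensors here are positive from $a$ to $a$, and their sum is $u_a\otimes\psi_a$. Expanding the exponential, we see that $M=e(a,b)\rho_s(a)$ has the form
\begin{equation}\label{doeblin}
M=Q+\theta\,u_a\otimes(\psi_a\circ T),
\end{equation}
where $\theta>0$ and $Q$ is positive from $b$ to $a$. (This is like Doeblin's condition for a Markov chain.) Also, $M-T$ is positive.

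Let $E_a$ be the span of $C_a^*$. Since $E_a\circ\rho(a)\subset E_b$ for all $b\neq a^{-1}$, these spaces have the same dimension. Hence they all coincide with a single invariant subspace $E$. It has dimension at least $2$.
\newline\newline
{\bf Case 1:\/} Suppose $E=V^*$. Define the convex cone
$$D_a=\{u+w:\ u\in C_a,\ \ |\psi(w)|\leq\tfrac12\psi(u)\mbox{ for all }\psi\in C_a^*\}.$$
Here $|w|$ is bounded by a multiple of $|u|$, and by Lemma \ref{strict} $\psi_a(u+w)$ is bounded below by a positive multiple of $|u|$. So $D_a$ is closed and contains no line. Lemma \ref{strict} also shows that $u_a\in{\rm int}\,D_a$.

Let $u+w\in D_b$ be nonzero. Then $Qu+Qw\in D_a$, because $Q$ is positive. Since $\psi_a\circ T\in C_b^*$, we have $\psi_a(T(u+w))\geq\psi_a(Tu)/2>0$. Equation \ref{doeblin} now gives $M(u+w)\in{\rm int}\,D_a$, and the Cone Criterion applies.
\newline\newline
{\bf Case 2:\/} Suppose $\dim E=2$. Then $\rho$ is reducible, hence Anosov. The space $E$ contains the covectors of all the limit flags. So $\rho(\gamma)$ has eigenvalues $\lambda_1,\lambda_3$ on $E$ and $\lambda_2$ on $V^*/E$. Since $V^*\circ X_a\subset E$, the representation $\rho_s$ preserves $E$ and agrees with $\rho$ on $V^*/E$.

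Let $\gamma$ be cyclically reduced, with first letter $a$. Since each $M-T$ is positive,
$$|\psi_a(\rho_s(\gamma)^nu_a)|\geq|\psi_a(\rho(\gamma)^nu_a)|.$$
Up to sign, the two factors of $p_\rho(\gamma)$ lie in $C_a$ and $C_a^*$. So, by Lemma \ref{strict}, the right side grows like $|\lambda_1|^n$. Hence $\rho_s(\gamma)$ has spectral radius at least $|\lambda_1|$ on $E$, and its determinant there is still $\lambda_1\lambda_3$. Therefore Equation \ref{gap} holds for $\rho_s$ for all $s\geq0$, and this path of Anosov representations stays in $\cB$.
\endproof

\subsection{Wide Strips}

\begin{lemma}\label{wide}
For $s$ large, $\rho_s\in\cB$ for all members of a given compact subset of $\cM$.
\end{lemma}

\startproof
$X_a$ has eigenvalues $0$ and $\pm m$, where $m=\sqrt{m_1m_2}$. Its right and left eigenvectors for $m$ are
$$\widehat u_a=\sqrt{m_1}\,v_y+\sqrt{m_2}\,v_z,\qquad\widehat\psi_a=\sqrt{m_2}\,\phi_y-\sqrt{m_1}\,\phi_z.$$
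So $e^{-sm}\rho_s(a)$ converges, locally uniformly on $\cM$, to a positive multiple of $\widehat u_a\otimes(\widehat\psi_a\circ\rho(a))$. Let $b\neq a^{-1}$. For $x\in\{y_a,-z_a\}$ and $x'\in\{y_b,z_b\}$, conditions (F1) and (F2) say that $\phi_x(\rho(a)v_{x'})$ has the sign of $\la x,ax'\ra$, namely $e(a,b)$. Hence $e(a,b)\widehat\psi_a(\rho(a)\widehat u_b)>0$. Now apply the Cone Criterion to narrow round cones about the $\widehat u_a$.
\endproof

\begin{lemma}\label{config}
The map $\pi:\cM\to L$ which records the flag at one fixed endpoint is a homotopy equivalence.
\end{lemma}

\startproof
Once the flags are given, $\rho(a)$ for a basis letter $a$ only has to carry one pair of transverse oriented flags to another pair with the same signs. The solutions form a coset of the positive diagonal group, which is contractible. So we may forget $\rho$ and study the flags alone.

Represent the endpoints by vectors $x_0,\ldots,x_n$ with $\la x_i,x_j\ra>0$ for $i<j$. The conditions on the flags read $\phi_i(v_j)>0>\phi_j(v_i)$ for $i<j$. The space of solutions fibers over the choice of $f_0$. Take $v_0=(1,0,0)$ and $\phi_0=(0,0,1)$. For $i,j\geq1$ we can then write
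$$v_i=(t_i,\alpha_i,1),\qquad\phi_i=(-1,\beta_i,t_i-\alpha_i\beta_i),$$
$$\phi_i(v_j)=t_i-t_j+\beta_i(\alpha_j-\alpha_i).$$
For each $(\alpha,\beta)\in\R^{2n}$ the allowed $t$ form a convex set. This set is nonempty, since we can take $t_1\gg\cdots\gg t_n$. An open subset of $\R^{2n}\times\R^n$ with nonempty convex slices has a continuous section and retracts onto it. So the fiber is contractible.
\endproof

\subsection{Proof of Statement 1}

Lemma \ref{frame} gives a continuous map $j:\cB\to\cM$. The centralizer of $\widehat\sigma$ in $SO(3)$ has order $2$. So the equivariant map $\pi\circ j$ carries the $SO(3)$-orbit $O$ of $\widehat\sigma$ homeomorphically onto $L$. In particular it is surjective on homotopy groups.

Let $g:S^n\to\cB$ be a map, $n\geq0$, such that $\pi\circ j\circ g$ extends over the ball. By Lemma \ref{config}, $j\circ g$ extends to a map of the ball into $\cM$. Insert strips of a large width $s$. By Lemma \ref{wide} we get a map of the ball into $\cB$. By Lemma \ref{strip}, its boundary values are homotopic to $g$ in $\cB$, through the widths from $0$ to $s$.

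Hence $\cB$ is connected and $\pi\circ j$ is injective on homotopy groups. By Whitehead's theorem, $\cB$ deformation retracts onto $O$.

\section{Negative Representations}

Here we prove Theorem \ref{two}. The limit points of $\widehat\sigma$ are collinear, so $\widehat\sigma$ is negative. Since $\cB(\sigma)$ is connected, all its members are negative.

\subsection{Finding the Surface}

Let $\rho$ be negative, with limit set $\Lambda\cong\partial\Gamma$ in the flag variety. Orient one limit flag $f_0$, and orient every other one so that $\phi_0(v)>0>\phi(v_0)$. Negativity then says that $\phi(v')\phi'(v)<0$ for any two distinct limit flags. Write $f<f'$ when $\phi(v')>0$.

\begin{lemma}
This relation is a linear order on $\Lambda$.
\end{lemma}

\startproof
If not, there are flags $f_1<f_2<f_3<f_1$, all different from $f_0$. Take a nontrivial relation $\sum_{i=0}^3t_iv_i=0$ with $t_0\geq0$. Applying $\phi_0$ shows that both signs occur among $t_1,t_2,t_3$. So, reading indices cyclically in $\{1,2,3\}$, there is some $i$ with $t_{i+1}\leq0<t_{i+2}$. But then $\phi_i(\sum t_jv_j)<0$.
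\endproof

Let $\widehat\Lambda$ consist of our oriented flags and their negatives. Starting the construction from any other member of $\widehat\Lambda$ gives the same set. Hence $\widehat\Lambda\to\Lambda$ is a double covering, and the associated cyclic order
$$-{\rm sign}\ \phi_1(v_2)\phi_2(v_3)\phi_3(v_1)$$
is locally constant on distinct triples. Each $\rho(\gamma)$ carries $\widehat\Lambda$ either to itself or to its image under $(v,\phi)\mapsto(v,-\phi)$. So $\Gamma$ preserves the cyclic order up to reversal.

We now use a consequence of the convergence group theorem [{\bf Bow}, \S 4]. If a group acts as a uniform convergence group on a cyclically ordered Cantor set, preserving the order up to reversal, then it acts convex cocompactly on $\H^2$, and the Cantor set is equivariantly order isomorphic to the limit set.

Choose a vector $x_0$ over the point corresponding to $f_0$, and assign our other oriented flags to the limit vectors $x$ with $\la x_0,x\ra>0$. Extend by $f_{-x}=-f_x$. Then $\phi_x(v_y)$ always has the sign of $\la x,y\ra$. Let $g\in SL_2^\pm(\R)$ represent $\gamma$. Up to positive multiples, there are signs with
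$$\rho(\gamma)v_y=s(y)v_{gy},\qquad\phi_x\circ\rho(\gamma)^{-1}=s^*(x)\phi_{gx}.$$
We get $s^*(x)s(y)=\det g$ whenever $[x]\neq[y]$. So $s$ is constant. Let $\sigma(\gamma)$ be the choice of $\pm g$ for which $s=1$. Then $\sigma$ is a Schottky representation. Taking $y$ to be the dominant eigenvector of $\sigma(\gamma)$, we see that $\rho\in\cB(\sigma)$.

\subsection{Distinguishing the Components}

We have $\cB(\sigma)=\cB(\sigma')$ exactly when the sign functions $\epsilon$ and $\epsilon'$ agree. Deformation and conjugation do not change $\epsilon$.

Conversely, suppose $\epsilon=\epsilon'$. Let $\gamma,\delta$ be noncommuting elements. For large $n$, the sign $\epsilon(\gamma^{2n}\delta^{2n})$ is that of the cross ratio $\tr(p(\gamma)p(\delta))$. It is negative exactly when the two attracting fixed points separate the two repelling ones. Pairs of fixed points are dense in $\partial\Gamma\times\partial\Gamma$, so $\sigma$ and $\sigma'$ induce the same cyclic order on $\partial\Gamma$ up to reversal. Hence they define the same marked surface. Its Teichm\"uller space is connected, and $\epsilon$ determines the lift to $SL_2^\pm(\R)$. This completes the proof of Theorem \ref{two}.

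\section{Faithful Neighborhoods}

\subsection{Real Eigenvalues}

The first lemma holds everywhere in $\cR$. The use of two conjugate matrices with a double eigenvalue comes from [{\bf CLP}, \S 3].

\begin{lemma}\label{real}
Let $U\subset\cR$ be an open set of faithful representations. Then $\rho(\gamma)$ has only real eigenvalues, for all $\rho\in U$ and $\gamma\in\Gamma$.
\end{lemma}

\startproof
Suppose not. Using Borel's theorem, we shrink $U$ and perhaps invert $\gamma$ to arrange the following. The eigenvalues of $\rho(\gamma)$ are $te^{\pm i\theta}$ and $t^{-2}$, with $t>1$ and $\theta\in(0,\pi)$. Also, $U\subset\cR^*$ is a box having $\theta$ as one coordinate. Let $\Pi$ and $Q$ be the spectral projections for $t^{-2}$ and $te^{i\theta}$. For $h,h'\in\Gamma$ we have
$$\tr\big(\Pi\rho(h'\gamma^nh)\big)=2t^n\,{\rm Re}\big(e^{in\theta}\zeta(\rho)\big)+O(t^{-2n}),$$
where $\zeta(\rho)=\tr(\Pi\rho(h')Q\rho(h))$.

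Choose a level set of $\theta$ with $\theta/\pi$ irrational. Its dimension exceeds $8$, so it contains two representations $\rho,\rho'$ which are not related by an automorphism of $G$. By Goursat's lemma $(\rho,\rho')$ is Zariski dense in $G\times G$. So we can choose $h,h'$ to make $\zeta(\rho)$ and $\zeta(\rho')$ independent over $\R$. For a suitable large $n$, and $w=h'\gamma^nh$, the function $\tr(\Pi\rho(w))$ has opposite signs at $\rho$ and $\rho'$. It therefore changes sign, and vanishes, on a nearby level set with $\theta/\pi$ rational.

At such a zero, some power $\rho(\gamma^m)$ is scalar on $\ker\Pi$. If $v$ spans the image of $\Pi$, then $v'=\rho(w)v$ lies in $\ker\Pi$. The matrices $\rho(\gamma^m)$ and $\rho(w\gamma^mw^{-1})$ both preserve the line spanned by $v'$ and the plane spanned by $v,v'$. So they generate a solvable group. Since $\rho$ is faithful and $\Gamma$ is free, $w$ commutes with $\gamma$. But then $v'$ is a multiple of $v$, a contradiction.
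\endproof

\subsection{The Interior of $\cW$}

\begin{lemma}\label{interior}
The interior of $\cW$ is $\cB$.
\end{lemma}

\startproof
Let $U\subset\cW$ be open. A dense subset of $U$ consists of faithful Zariski dense representations. These do not have dense image, because each element has a real eigenvalue of maximal modulus. So they are discrete, and hence $U\subset\DF$. Let $\rho\in U$. We show that $\rho\in\cB$.
\newline\newline
{\bf Case 1:\/} Suppose $\rho$ is irreducible. Let $S$ be the compact core of $\H^2/\Gamma$ and let $\mathfrak g=\mathfrak{sl}_3(\R)$. By Poincar\'e duality, $H^2(S,\partial S;\mathfrak g)$ is dual to the space of $Z\in\mathfrak g$ with $\rho(\gamma)Z\rho(\gamma)^{-1}=(\det\gamma)Z$ for all $\gamma$. This space is zero, by strong irreducibility. So $H^1(S;\mathfrak g)\to H^1(\partial S;\mathfrak g)$ is onto. Hence evaluation at any peripheral element $c$ is a submersion at $\rho$.

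Thus $\epsilon(c)r(g)$ is an eigenvalue of every $g$ near $\rho(c)$. This forces $\rho(c)$ to be proximal. Otherwise we could make some other eigenvalue larger in modulus, or split a repeated eigenvalue into a non-real pair of maximal modulus. The same goes for $c^{-1}$.

So, a small closed ball about $\rho$ consists of admissible representations. On this ball the maps $\rho'\mapsto\rho'_s$ are continuous, and they converge uniformly to the identity as $s\to0$. By Brouwer's theorem $\rho=\rho'_s$ for some admissible $\rho'$ and some $s>0$. Lemma \ref{strip} gives $\rho\in\cB$.
\newline\newline
{\bf Case 2:\/} Suppose $\rho$ is reducible. It is block triangular, with diagonal blocks $\eta:\Gamma\to GL_2(\R)$ and $\chi=1/\det\eta$. Every small deformation of $\eta$ occurs in $U$. The action of $\eta$ on $\H^2$ is faithful, because its kernel is solvable and normal. By Lemma \ref{real} it has no elliptic elements, so it is discrete. It has no cusps, because the submersion argument above would let us make a parabolic element elliptic. So the action is convex cocompact. Let $\ell(\gamma)$ denote its translation lengths.

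We claim that $\chi(\gamma)$ is never the dominant eigenvalue of $\rho(\gamma)$. Otherwise, for any $w\in[\Gamma,\Gamma]$ and large $n$, the dominant eigenvalue of $\rho(\gamma^{2n}w)$ is $\chi(\gamma)^{2n}>0$. Then $\tr(p(\gamma)\sigma(w))\geq0$ for all $w\in[\Gamma,\Gamma]$, contradicting the half-plane property.

The eigenvalues of $\eta(\gamma)$ have moduli $|\chi(\gamma)|^{-1/2}e^{\pm\ell(\gamma)/2}$. So the claim, for $\gamma$ and $\gamma^{-1}$, says that $3\big|\log|\chi|\big|\leq\ell$. Inserting thin strips along a cut system of a hyperbolic surface increases all lengths by a definite factor [{\bf Th}], [{\bf DGK}]. As in Case 1, $\eta$ arises this way from a nearby representation, which we can take to have the same $\chi$. Applying the claim to that one gives $3\big|\log|\chi|\big|\leq(1-\kappa)\ell$ for some $\kappa>0$. Hence $\log|\lambda_1/\lambda_2|\geq\kappa\ell/2$, and Equation \ref{gap} holds.
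\endproof

\subsection{Persistence of Signs}

\begin{lemma}\label{persist}
If $\rho_1\in\overline{\cB}\cap\cR^*$ has a neighborhood of faithful representations, then it has a neighborhood contained in $\cW$.
\end{lemma}

\startproof
We first find $\delta\in\Gamma$ such that $\rho_1(\delta)$ is loxodromic with $\lambda_3<0$. Since $\rho_1$ is Zariski dense and has only real eigenvalues, some $\rho_1(\delta_0)$ is loxodromic. By the half-plane property and compactness, finitely many translates of the set $\{w:\tr(p(\delta_0)\sigma(w))<0\}$ cover $\Gamma$. So this set has Zariski dense image, and contains some $w$ with $\tr(p_{\rho_1}(\delta_0^{\pm1})\rho_1(w^{\pm1}))\neq0$. We take $\delta=(\delta_0^{2n}w)^{-1}$ with $n$ large.

Let $U\subset\cR^*$ be a ball of faithful representations about $\rho_1$, on which $\delta$ keeps these properties. Fix $\gamma\neq1$. Let $U_\pm\subset U$ be the open sets where $\rho(\gamma)$ is proximal with dominant eigenvalue of sign $\pm$. Their union is dense, by Lemma \ref{real} and Borel's theorem. Since $U$ meets $\cB$, the set $U_{\epsilon(\gamma)}$ is nonempty. It suffices to show that the other one is empty.

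If not, the two closures meet at some $\rho_*\in U$. The eigenvalues of $\rho_*(\gamma)$ are $\mu,-\mu,-\mu^{-2}$, with $\mu\geq1$. For $\rho$ near $\rho_*$, the matrix $\rho(\gamma)$ has one positive eigenvalue $\lambda$, with projection $\Pi_\rho$, and two negative eigenvalues $-\beta_1,-\beta_2$, with $\beta_1\leq\beta_2$. Let $\Pi=\Pi_{\rho_*}$.
\newline\newline
{\bf Claim:\/} There is a rank one matrix $N$, with $\Pi N=N\Pi=0$, such that for every $b\neq0$ the matrix $\Pi+bN$ is a limit of matrices $\rho(\gamma)^n/\lambda^n$ with $\rho\to\rho_*$.
\newline

Suppose $\mu>1$. Let $N$ be the projection for $-\mu$. Any small ball about $\rho_*$ meets both $U_+$ and $U_-$. So for all large $n$ it contains a point where $(\beta_2/\lambda)^n=|b|$. We choose the parity of $n$ to match the sign of $b$.

Suppose $\mu=1$. Let $B$ be the restriction of $-\rho(\gamma)$ to $\ker\Pi_\rho$. At $\rho_*$ we have $B=1+N$ with $N$ nilpotent, and $N\neq0$ because $\rho_*(\gamma^2)\neq1$. We extend $N$ by zero on the image of $\Pi$. By the Cayley--Hamilton theorem,
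$$B^n=\beta_1^n+q_n(B-\beta_1),\qquad q_n=\sum_{i=0}^{n-1}\beta_1^i\beta_2^{n-1-i}.$$
The ratio $q_n/\lambda^n$ equals $n$ at $\rho_*$ and tends to $0$ on $U_+$. So for all large $n$ it equals $|b|$ somewhere in our small ball. At such a point $(\beta_1/\lambda)^n\leq\beta_1|b|/n$. Choosing the parity of $n$ again, we get the claim.

We have $\wedge^2(\Pi+bN)=bF$ for a fixed $F\neq0$. Let $h=\rho_*(h_1\delta^mh_2)$. By Zariski density we can choose $h_1,h_2\in\Gamma$ so that, as $m\to\infty$, the product
$$\tr(\Pi h)\ \tr(Nh)\ \tr(F\circ\wedge^2h)$$
is asymptotic to a nonzero multiple of $\lambda_1^{2m}\lambda_3^{-m}$. Here the eigenvalues are those of $\rho_*(\delta)$. Since $\lambda_3<0$, we can fix $m$ so that the product is negative.

Take $b=-\tr(\Pi h)/\tr(Nh)$. The matrix $(\Pi+bN)h$ has trace and determinant $0$, and its exterior square has positive trace. So it has non-real eigenvalues. By the claim, so does $\rho(\gamma^nh_1\delta^mh_2)$ for some $n$ and some $\rho\in U$. This contradicts Lemma \ref{real}.
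\endproof

\subsection{Proof of Statement 2}

Let $U$ be the component of the interior of the set of faithful representations which contains $\cB$. By \S\ref{generic}, the set $U\cap\cR^*$ is connected and dense in $U$. Its subset $\cB\cap\cR^*$ is open, and is closed by Lemmas \ref{persist} and \ref{interior}. So the two sets agree, and $U\subset\overline{\cB}\subset\cW$. Lemma \ref{interior} now gives $U=\cB$. Since $\cB\subset\DF$, it is also a component of the interior of $\DF$.

\section{The Boundary}

On $\partial\cB$ the peripheral elements need not be loxodromic. For instance, they are not in the Pappus groups. So here we use strips which make no reference to eigenvectors.

\subsection{Some Vector Fields}

We identify a tangent vector $\dot\rho$ with the cocycle $\gamma\mapsto\dot\rho(\gamma)\rho(\gamma)^{-1}$. Call a vector field {\it inner\/} if it is the coboundary of a smooth $\mathfrak g$-valued function of $\rho$.

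Fix $o\in\H^2$. Let $H\subset\H^2$ be a half-plane whose boundary geodesic ends in two different gaps. Given a smooth $\mathfrak g$-valued function $A$ of $\rho$, let $Z(H,A)$ be the vector field with cocycle
$$\gamma\mapsto\sum_{g\in\Gamma}\big(1_{gH}(\gamma o)-1_{gH}(o)\big)\,\rho(g)A\rho(g)^{-1}.$$
The sum is finite. Moving $o$ changes the field by an inner one. If $H=H_a$ is the half-plane over $I_a$ then, up to an inner field, we have $\dot\rho(a)=A\rho(a)$ and the letters other than $a^{\pm1}$ do not move.

Let $\Omega$ be one of the two gaps at the ends of $\partial H$. Let $c$ be the generator of its stabilizer whose attracting fixed point is an ideal point of $H$. Define
$$Z(H,\Omega)=Z(H,\log\rho(c^2)).$$
This field is smooth near $\overline{\cB}$, because $\rho(c^2)$ has positive eigenvalues on $\overline{\cB}$.

\begin{lemma}\label{flow}
The forward flow of $Z(H,\Omega)$ preserves $\cB$.
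\end{lemma}

\startproof
Call a field $Z$ {\it good\/} if there are smooth maps $\Phi_s(\rho)=\rho+sZ(\rho)+O(s^2)$ which send $\cB$ into $\cW$ for $s\geq0$. On any relatively compact open set these maps are open for small $s$. So, by Lemma \ref{interior}, they send $\cB$ into $\cB$. By Euler's method, the forward flow of a sum of good fields sends $\cB$ into $\overline{\cB}$. Being open, it preserves $\cB$. Inner fields are good.

Suppose first that $H=H_a$. Let $A=\log\rho(c^2)$, and let $\Phi_s$ replace $\rho(a)$ by $\exp(sA)\rho(a)$. Since $\cW$ is closed, it suffices to show that $\Phi_s(\rho)\in\cW$ for irreducible $\rho\in\cB$.

Enlarge each $I_b$ to an interval $I_b'$ by adding the closures of the gaps at its ends, and enlarge $J_b,C_b$ to $J_b',C_b'$ accordingly. We still have $e(b,d)\rho(b)C_d'\subset C_b'$ for $d\neq b^{-1}$. These cones are proper. They span $V$ by irreducibility, as in Lemma \ref{strip}, and by transversality a limit covector from outside $I_b'$ does not vanish on $C_b'-\{0\}$.

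Let $x_\pm\in J_a'$ lie over the attracting and repelling fixed points of $c$. The cone $C_a'$ is generated by $v_{x_-}$, which is an eigenvector of $A$, and by vectors $v_x$ with $x=\alpha x_+-\beta x_-$ and $\alpha,\beta\geq0$. By (F2), $p_\rho(c)v_x$ and $-p_\rho(c^{-1})v_x$ are nonnegative multiples of $v_{x_+}$ and $v_{x_-}$. Up to adding a scalar, $A$ is a positive combination of $p_\rho(c)$ and $-p_\rho(c^{-1})$. So $A$ plus a large scalar preserves $C_a'$, and hence $\exp(sA)$ does too. The same argument applies to $a^{-1}$, with $a^{-1}c^{-1}a$ in place of $c$. Equation \ref{signs} and Perron--Frobenius now give $\Phi_s(\rho)\in\cW$.

Now let $H$ be general. Only finitely many translates of $\partial H$ meet $\partial H$, even at infinity. By residual finiteness, $\partial H$ embeds in a finite cover of the surface. If it separates this cover, then neither side is simply connected, and it is nonseparating in a further double cover. Both properties persist in further covers. So there is a finite index normal subgroup $\Gamma'$ such that each translate of $\partial H$ belongs to some cut system for $\Gamma'$.

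We have $\log\rho(c^{2m})=m\log\rho(c^2)$ on $\overline{\cB}$. So, by the first case, restriction to $\Gamma'$ carries $Z(H,\Omega)$ to a sum of good fields for $\Gamma'$. If a forward orbit left $\cB$, its first exit point would thus be Anosov on $\Gamma'$, hence Anosov, hence in $\cB$.
\endproof

\begin{lemma}\label{span}
At a Zariski dense $\rho_1\in\overline{\cB}$, the fields $Z(H,\Omega)$ and the inner fields span the tangent space of $\cR$.
\end{lemma}

\startproof
Fix a basis letter $a$, and let $\Omega$ be any gap outside $I_a'$. Join a point of $\Omega$ to the two endpoints of $I_a$. These geodesics bound half-planes $H'\subset H''$ with $H''=H'\cup H_a\cup\Delta$, where $\Delta$ is an ideal triangle. Both half-planes determine the same matrix $A_\Omega=\log\rho_1(c^2)$. The triangle contains only finitely many points of $\Gamma o$, so
$$Z(H'',\Omega)-Z(H',\Omega)-Z(H_a,A_\Omega)$$
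is inner. It remains to show that these matrices $A_\Omega$ span $\mathfrak g$.

They are nonzero because $\rho_1$ is faithful. Finitely many translates of $\R\P^1-I_a'$ cover the limit set, so all but finitely many gaps lie in one of these translates. If our matrices did not span, all the $\rho_1(\Gamma)$-conjugates of one of them would lie in a finite union of proper subspaces. This contradicts Zariski density.
\endproof

\subsection{Proof of Statement 3}

Let $\rho_1\in\partial\cB$ be Zariski dense. By Lemmas \ref{flow} and \ref{span} there are fields $Z_1,\ldots,Z_{8k}$, independent at $\rho_1$, whose forward flows preserve $\cB$. Take coordinates in which the $Z_i(\rho_1)$ form the standard basis. Let $\Psi(\rho,t)$ be the result of applying the flows in turn, for times $t_1,\ldots,t_{8k}$.

By the Inverse Function Theorem, the equation $\Psi(\rho,t)=\rho+w$ has a solution $t=w+o(|w|)$ as $(\rho,w)\to(\rho_1,0)$. If $w$ lies in a narrow round cone about $(1,\ldots,1)$, then all the $t_i$ are positive. So, near $\rho_1$, the open set $\cB$ is closed under adding short vectors from a fixed open cone. Near a boundary point, such a set is the region above the graph of a Lipschitz function. This completes the proof of Theorem \ref{one}.

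\section{References}

{\parindent=0pt\parskip=8pt

[{\bf Bar}] T. Barbot, {\it Three-dimensional Anosov flag manifolds\/}, Geom. Topol. {\bf 14} (2010)

[{\bf BLV}] T. Barbot, G.-S. Lee, V. P. Val\'erio, {\it Pappus theorem, Schwartz representations and Anosov representations\/}, Ann. Inst. Fourier {\bf 68} (2018)

[{\bf BF}] M. Bobb, J. Farre, {\it Boundary of Anosov coaffine representations\/}, arXiv 2610.14897

[{\bf BPS}] J. Bochi, R. Potrie, A. Sambarino, {\it Anosov representations and dominated splittings\/}, J. Eur. Math. Soc. {\bf 21} (2019)

[{\bf Bor}] A. Borel, {\it On free subgroups of semi-simple groups\/}, Enseign. Math. {\bf 29} (1983)

[{\bf Bow}] B. Bowditch, {\it Cut points and canonical splittings of hyperbolic groups\/}, Acta Math. {\bf 180} (1998)

[{\bf BD}] S. Bronstein, C. Davalo, {\it Anosov deformations of Barbot representations\/}, arXiv 2502.09107

[{\bf BZ}] J.-P. Burelle, N. \v{Z}ager Korenjak, {\it Proper affine deformations of positive representations\/}, arXiv 2405.14658

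[{\bf CLP}] L. Carvajales, P. Lessa, R. Potrie, {\it Quasi-isometric free group representations into $SL_3(\R)$\/}, arXiv 2411.03509

[{\bf DGK}] J. Danciger, F. Gu\'eritaud, F. Kassel, {\it Margulis spacetimes via the arc complex\/}, Invent. Math. {\bf 204} (2016)

[{\bf FG}] V. Fock, A. Goncharov, {\it Moduli spaces of local systems and higher Teichm\"uller theory\/}, Publ. IHES {\bf 103} (2006)

[{\bf GM}] W. Goldman, J. Millson, {\it Local rigidity of discrete groups acting on complex hyperbolic space\/}, Invent. Math. {\bf 88} (1987)

[{\bf GW}] O. Guichard, A. Wienhard, {\it Anosov representations: domains of discontinuity and applications\/}, Invent. Math. {\bf 190} (2012)

[{\bf K}] F. Kassel, {\it Geometric structures and representations of discrete groups\/}, Proc. ICM (2018)

[{\bf KP}] F. Kassel, R. Potrie, {\it Eigenvalue gaps for hyperbolic groups and semigroups\/}, J. Mod. Dyn. {\bf 18} (2022)

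[{\bf Lab}] F. Labourie, {\it Anosov flows, surface groups and curves in projective space\/}, Invent. Math. {\bf 165} (2006)

[{\bf Lah}] M. Lahn, {\it Reducible suspensions of Anosov representations\/}, preprint (2023)

[{\bf LLS}] G.-S. Lee, J. Lee, F. Stecker, {\it Anosov triangle reflection groups in $SL(3,\R)$\/}, arXiv 2106.11349

[{\bf P}] R. Potrie, {\it Robust dynamics, invariant structures and topological classification\/}, Proc. ICM (2018)

[{\bf S0}] R. E. Schwartz, {\it Pappus's theorem and the modular group\/}, Publ. IHES {\bf 78} (1993)

[{\bf S1}] R. E. Schwartz, {\it Patterns of geodesics, shearing, and Anosov representations of the modular group\/}, arXiv 2412.18457

[{\bf S2}] R. E. Schwartz, {\it On Pappus and Anosov representations of the modular group\/}, arXiv 2605.15317

[{\bf Su}] D. Sullivan, {\it Quasiconformal homeomorphisms and dynamics II\/}, Acta Math. {\bf 155} (1985)

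[{\bf Th}] W. Thurston, {\it Minimal stretch maps between hyperbolic surfaces\/}, arXiv math/9801039

[{\bf Ts}] K. Tsouvalas, {\it Robust quasi-isometric embeddings of virtually free groups\/}, arXiv 2603.25098

}

\end{document}
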